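\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Piv}{\operatorname{Piv}}
\newcommand{\eps}{\varepsilon}

\title{Crossing times fluctuate and are noise sensitive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be the time needed to cross a rectangle with sides of order $n$ from
left to right, in first passage percolation on $\Z^2$ with nonconstant weights
bounded away from $0$ and $\infty$. We prove that
$\sup_m\P(m\le T\le m+1)\to0$, with no assumption on the limit shape. Thus the
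fluctuations of $T$ diverge. For two-valued weights we then prove that the
events $\{T\le m\}$ are noise sensitive, with no restriction on the competing
paths. This holds in every rectangle of aspect ratio height/width greater than
one. It also holds in the square unless the limit shape is itself a square, and
in particular for the weights $1$ and $2$. Both results rest on a geometric
fact: almost every long piece of an optimal crossing can be made much faster by
lowering the weights in a box around it.
\end{abstract}

\section{Introduction of the model and results}\label{s1}

Give the nearest-neighbor edges $e$ of $\Z^2$ independent passage times $t(e)$
with distribution $F$. We assume throughout that
\begin{equation}\label{hyp}
\text{the support of $F$ has smallest point $a$ and largest point $1$, where } 0<a<1 .
\end{equation}
After a change of scale, this covers every nonconstant law on a compact subset
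of $(0,\infty)$. For a path $P$, let $T(P)$ be the sum of its passage times,
$|P|$ its number of edges, and $\Delta(P)=(\Delta_1(P),\Delta_2(P))$ its last
vertex minus its first. Let $T(u,v)$ be the least time of a path from $u$ to
$v$. For vectors, $|v|$ is the $\ell^1$ norm.

The time constant $\mu(v)=\lim_k\E T(0,kv)/k$ extends to a norm on $\R^2$ with
the symmetries of the lattice. Its unit ball is the \emph{limit shape}. Put
$\mu_1=\mu(1,0)$. Subadditivity, \eqref{hyp} and symmetry give
\begin{equation}\label{basic}
\E T(u,v)\ge\mu(v-u),\qquad \mu(v)\ge a|v|,\qquad \mu(v)\ge\mu_1|v_1| .
\end{equation}

Our subject is the crossing time of a rectangle. In the strip
$S=\Z\times\{0,\dots,H\}$, \emph{line $x$} means the set of vertices with first
coordinate $x$. Define
\[
T=T_{n,H}=\min\{T(P): P\text{ is a path in $S$ from line $0$ to line $n$}\}.
\]
A minimizing path is an \emph{optimal crossing}. It is self-avoiding and meets
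lines $0$ and $n$ only at its ends, so $T$ is the left--right crossing time of
$[0,n]\times[0,H]$. Since $T\le n$, an optimal crossing has at most $Ln$ edges,
where $L=1/a$. We fix $\kappa\ge1$ and always assume that
\[
n/\kappa\le H\le\kappa n .
\]
The letters $C$ and $c$ stand for positive constants that depend only on $F$
and $\kappa$ and may change from line to line.

We first recall what is known about fluctuations. For the passage time between
two points at distance $n$, Newman and Piza \cite{NP} and Pemantle and Peres
\cite{PP} showed that the variance is at least $c\log n$. The method of
\cite{NP} requires $F(\{a\})<\vec p_c$, where $\vec p_c$ is the critical value
of oriented percolation. If $F(\{a\})>\vec p_c$, there is a cone of directions
in which oriented paths of $a$-edges percolate \cite{DL,Mar}, and there the
variance is bounded. Zhang \cite{Zh} showed that it still diverges in the axis
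direction, and Auffinger and Damron \cite{AD} treated all directions outside the
cone. Lower bounds on the fluctuations themselves, and small ball estimates, are
in \cite{BC,DHHX,El}.

These logarithmic bounds use the fact that the path starts at a known point. At
distance $r$ from that point it must use one of $O(r)$ edges. This contributes
$1/r$ to the variance, and $\sum 1/r$ diverges. A crossing has no known point.
Each of the $n$ lines contributes $1/n$, and the same method gives only a
constant. Damron, Houdr\'e and \"Ozdemir \cite{DHO} obtained a polynomial lower
bound for the square when the weights are exponential, under a curvature
assumption on the limit shape. Strict convexity of the limit shape has recently
been proved for exponential weights \cite{OAI}; see also \cite{AB}. We know of
no comparable information for two-valued weights. To our knowledge, it has been
open whether the fluctuations of $T_{n,n}$ diverge even for the weights $1$
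and $2$.

The second question concerns noise. Let $\omega^\eps$ be obtained from the
configuration $\omega$ by resampling each weight independently with probability
$\eps$. A sequence of functions $h_n$ with values in $[0,1]$ is \emph{noise
sensitive} \cite{BKS1} if $\Cov(h_n(\omega),h_n(\omega^\eps))\to0$ for every
$\eps\in(0,1)$. Benjamini asked whether, for two-valued weights, the event that
the passage time between two distant points exceeds its median is noise
sensitive. Ahlberg and de la Riva \cite{AR} studied the question for crossings
of a square. They proved noise sensitivity when only paths of vertical
fluctuation less than $n^{1/22}$ are allowed to compete. The case of
unrestricted crossings remained open.

Our starting point is the idea of Zhang \cite{Zh}. An optimal path in the axis
direction cannot consist mostly of monotone pieces of $a$-edges, because such
pieces run in the wrong directions. So it has a positive density of slow edges
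or detours. Lowering all the weights in a box around either kind of defect saves
time, and this saving can be inserted in the martingale inequality of Newman and
Piza.

We use that inequality in the opposite direction. If $T$ had an atom, the
inequality would show that the height at which the optimal crossing meets a
typical line cannot be predicted from either side of the line. We then show,
with Szemer\'edi's regularity lemma, that such unpredictability forces a
positive fraction of all heights to be nearly optimal. This contradicts the same
martingale inequality.

Both kinds of defect are measured by the \emph{surplus}
\[
D(P)=T(P)-a|\Delta(P)| .
\]
It vanishes exactly when $P$ is a monotone path of $a$-edges. For an optimal
crossing $\gamma$, let $P_x$ be the subpath between its first and last visits to
line $x$. For $\ell\ge2$ put
\[
\rho(\ell)=\frac{n\log\ell}{\ell}+\sqrt n\log n .
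\]

\begin{thm}\label{thm1}
Assume \eqref{hyp}. There are constants $c_1,C>0$ such that, for large $n$, the
following holds with probability at least $1-n^{-5}$. For every optimal crossing
$\gamma$ and every integer $\ell\ge2$:
\begin{itemize}
\item[(a)] at most $C\rho(\ell)$ subpaths $P$ of $\gamma$ have $|P|=\ell$ and
$D(P)<c_1\ell$;
\item[(b)] the lines $x$ with $\ell\le|P_x|<2\ell$ contain, in total, at most
$C\rho(\ell)$ vertices of $\gamma$, and $|P_x|\le C\sqrt n\log n$ for all $x$;
\item[(c)] every subpath $P$ of $\gamma$ satisfies
$\mu(\Delta(P))-\mu_1\Delta_1(P)\le C\sqrt n\log n$.
\end{itemize}
\end{thm}

\begin{rem}
Part (a) is the counterpart for crossings of Theorem 1 in \cite{Zh}. We need the
stronger conclusion that nearly all pieces are defective, and not just a
positive fraction of them.
\end{rem}

Our first main result says that the crossing time has no atoms in the limit.

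\begin{thm}\label{thm2}
Assume \eqref{hyp}. Then
\[
Q_n:=\sup_{n/\kappa\le H\le\kappa n}\ \sup_{m\in\R}\ \P(m\le T_{n,H}\le m+1)
\longrightarrow0\qquad(n\to\infty).
\]
In particular, $\operatorname{Var}T_{n,n}\to\infty$, and no centering makes
$T_{n,n}$ tight along any subsequence.
\end{thm}

\begin{rem}
The direction of the crossing matters. If $F(\{a\})>\vec p_c$, then a large
square turned by $45^\circ$ is crossed with high probability by an oriented path
of $a$-edges, and its crossing time is then deterministic.
\end{rem}

\begin{rem}
Because it uses the regularity lemma, the proof gives no useful rate for $Q_n$.
\end{rem}

To state the second main result, let
\[
s=\max\{u\ge0:\ \mu(1,u)=\mu_1\}.
\]
By \eqref{basic} and symmetry, $s\le1$. Equality holds only if the limit shape
is a square with sides parallel to the axes.

\begin{thm}\label{thm3}
Suppose that $\P(t(e)=a)=p$ and $\P(t(e)=1)=1-p$, where $0<a,p<1$. Fix
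$\lambda>0$. If $(s+\lambda)n\le H_n\le\kappa n$, then for every sequence of
thresholds $m_n$ the indicators of the events $\{T_{n,H_n}\le m_n\}$ are noise
sensitive.
\end{thm}

\begin{rem}
If $m_n$ is a median, these events have probability tending to $1/2$, by
Theorem~\ref{thm2}. So the conclusion is not vacuous.
\end{rem}

\begin{rem}\label{rem:square}
Theorem \ref{thm3} applies, for all $a$ and $p$, when $H_n/n$ tends to a limit
greater than $1$. It applies to the square whenever $s<1$. Since
$\mu(1,1)\ge2a$, it is enough for this that $\mu_1<2a$. That inequality holds if
$\E t(e)<2a$, and by Lemma \ref{lem:mar} it also holds if $p\ge\vec p_c$. After
rescaling, the first case includes the weights $1$ and $2$ with any $p$, and the
uniform law on any two values with ratio less than $3$.
\end{rem}

\begin{rem}
Two things are not proved here. We do not rule out $s=1$ for the remaining
values of $a$ and $p$. We also do not answer Benjamini's question in its
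original form, for the time between two points.
\end{rem}

\section{Preliminaries for the proof of Theorem \ref{thm1}}\label{s2}

We quote three results. The first is Talagrand's concentration inequality
\cite{Tal}, applied to a concave function whose Euclidean Lipschitz constant is
at most $\sqrt N$.

\begin{lem}[Talagrand]\label{lem:tal}
Let $\mathcal A$ be a finite nonempty family of sets of at most $N$ edges, and
let $Z=\min_{A\in\mathcal A}\sum_{e\in A}t(e)$. Then
$\P(|Z-\E Z|\ge u)\le Ce^{-cu^2/N}$ for all $u>0$.
\end{lem}

\begin{lem}[Alexander \cite{Al}]\label{lem:al}
For $n\ge2$, $\E T(0,(n,0))\le\mu_1n+C\sqrt n\log n$.
\end{lem}

\begin{lem}[Marchand {\cite[Theorems 1.3 and 1.4]{Mar}}]\label{lem:mar}
If $F(\{a\})<\vec p_c$, then $\mu(v)>a|v|$ for all $v\ne0$. If
$F(\{a\})\ge\vec p_c$, there is $\beta\in[1/2,1)$ such that $\mu(v)=a|v|$
implies $|v_1|\le\beta|v|$, and $\beta\mu_1<a$.
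\end{lem}

The next lemma says that no direction is both in the percolation cone and
efficient for horizontal progress.

\begin{lem}\label{lem:key}
There is $c_0>0$ such that, for all $v\in\R^2$,
\[
\bigl[\mu(v)-a|v|\bigr]+\bigl[\mu(v)-\mu_1v_1\bigr]\ge c_0|v| .
\]
\end{lem}

\begin{proof}
Both brackets are continuous, nonnegative and positively homogeneous. It is
therefore enough to show that they cannot both vanish at some $v$ with $|v|=1$.
If they did, Lemma~\ref{lem:mar} would give $F(\{a\})\ge\vec p_c$ and
$a=\mu(v)=\mu_1v_1\le\beta\mu_1<a$.
\end{proof}

\begin{lem}\label{lem:upper}
For large $n$, $\P(T>\mu_1n+C\sqrt n\log n)\le n^{-10}$.
\end{lem}

\begin{proof}
Cut the middle row of the rectangle into $\lceil4L\kappa\rceil$ segments of
nearly equal length. An optimal path in $\Z^2$ between the ends of a segment of
length $d$ has at most $Ld$ edges, so it stays in $S$ when $n$ is large. Hence
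$T$ is at most the sum of these point-to-point times. Apply Lemmas
\ref{lem:tal} and \ref{lem:al} to each of them.
\end{proof}

For $1\le k\le Ln$ put
\[
\Lambda_k=\sqrt{nk\log(3Ln/k)}+\sqrt n\log n .
\]
This is increasing in $k$. From now on, subpaths have at least one edge.

\begin{lem}\label{lem:pieces}
For large $n$, the following holds with probability at least $1-n^{-10}$. If a
self-avoiding path in $S$ starts on line $0$ and has at most $Ln$ edges, and
$P^1,\dots,P^k$ are edge-disjoint subpaths of it, then
\[
\sum_{i=1}^k\bigl[\mu(\Delta(P^i))-T(P^i)\bigr]\le C\Lambda_k .
\]
\end{lem}

\begin{proof}
Fix $k$, and list the endpoints $u_1,v_1,\dots,u_k,v_k$ in their order along the
path. The list is determined by the starting height of the path and by $2k$
vectors of total norm at most $Ln$. So the number of lists is at most
\[
(H+1)\,2^{4k}\binom{\lfloor Ln\rfloor+4k}{4k}\le(H+1)\exp\bigl(Ck\log(3Ln/k)\bigr).
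\]
For a fixed list, let $Z$ be the least total time of $k$ edge-disjoint paths
joining $u_i$ to $v_i$ and having at most $Ln$ edges in all. Then
$Z\ge\sum_iT(u_i,v_i)$, so $\E Z\ge\sum_i\mu(v_i-u_i)$ by \eqref{basic}. By Lemma
\ref{lem:tal}, $Z$ falls below this sum by more than $C'\Lambda_k$ with
probability at most
\[
C\exp\bigl(-cC'^2[k\log(3Ln/k)+\log^2n]\bigr).
\]
Take $C'$ large, and sum over the lists and over $k$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s3}

Assume that $T\le\mu_1n+C\sqrt n\log n$ and that the event of Lemma
\ref{lem:pieces} occurs. Let $P^1,\dots,P^k$ be edge-disjoint subpaths of an
optimal crossing $\gamma$. Then
\begin{equation}\label{fast}
\sum_i\bigl[\mu(\Delta(P^i))-T(P^i)\bigr]\le C\Lambda_k .
\end{equation}
The rest of $\gamma$ consists of at most $k+1$ subpaths. By Lemma
\ref{lem:pieces} and \eqref{basic}, their total time is at least $\mu_1$ times
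their total horizontal displacement, minus $C\Lambda_k$. Subtracting this from
the upper bound on $T$ gives
\begin{equation}\label{waste}
\sum_i\bigl[T(P^i)-\mu_1\Delta_1(P^i)\bigr]\le C\Lambda_k .
\end{equation}
Part (c) follows by adding \eqref{fast} and \eqref{waste} with $k=1$.

Next suppose that every term in \eqref{fast}, or every term in \eqref{waste}, is
at least $c\ell$. Then $k\ell\le C\Lambda_k$. So either
$k\ell\le C\sqrt n\log n$, or $\ell^2\le Cu\log u$ with $u=3Ln/k$. In the second
case $u\ge c\ell^2/\log\ell$. In both cases
\begin{equation}\label{count}
k\ell\le C\rho(\ell).
\end{equation}

To prove (a), let $c_1=\min(a/2,c_0/8)$. Suppose that $|P|=\ell$ and
$D(P)<c_1\ell$, and write $v=\Delta(P)$. Since $T(P)\ge a\ell$, we have
$|v|\ge\ell/2$. By Lemma \ref{lem:key},
\[
2\bigl[\mu(v)-T(P)\bigr]+D(P)+\bigl[T(P)-\mu_1v_1\bigr]\ge c_0\ell/2 .
\]
Hence one of the two brackets is at least $c_0\ell/8$. By \eqref{count}, an
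edge-disjoint family of such subpaths has at most $C\rho(\ell)/\ell$ members.
The subpaths of length $\ell$ split into $\ell$ edge-disjoint families,
according to their starting index modulo $\ell$. This proves (a).

To prove (b), note that $\Delta_1(P_x)=0$, so the term of $P_x$ in
\eqref{waste} is at least $a|P_x|$. Taking $k=1$ gives
$|P_x|\le C\sqrt n\log n$. Among the paths $P_x$ with $\ell\le|P_x|<2\ell$,
choose a maximal edge-disjoint family. By \eqref{count}, it has
$k\le C\rho(\ell)/\ell$ members. Each of the other paths shares an edge with a
member. So all of them lie in a union of $k$ subpaths of $\gamma$ of length at
most $6\ell$. Since $P_x$ contains every vertex of $\gamma$ on line $x$, part
(b) follows. \qed

\section{Corollaries of Theorem \ref{thm1}}\label{s4}

From now on, $\gamma$ is one optimal crossing, chosen by a fixed measurable
rule. Given integers $r,\ell\ge2$, call line $x$, $1\le x\le n-1$,
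\emph{regular} if the following three conditions hold:
\begin{itemize}
\item[(R1)] $|P_x|\le r$;
\item[(R2)] the $\ell$ edges of $\gamma$ just before its first visit to line $x$
exist and form a path of surplus at least $c_1\ell$;
\item[(R3)] the same is true of the $\ell$ edges just after the step by which
$\gamma$ leaves line $x$ for the last time.
\end{itemize}

\begin{cor}\label{cor1}
For fixed $r$ and $\ell$, the expected number of lines that are not regular is
at most $Cn\bigl(r^{-1}\log r+\ell^{-1}\log\ell\bigr)+o(n)$.
\end{cor}

\begin{proof}
For (R1), sum Theorem \ref{thm1}(b) over the $O(\log n)$ lengths $2^jr$. The
subpaths in (R2) and (R3) exist if $\ell\le x\le n-\ell-1$. In each condition,
distinct lines give distinct subpaths, so Theorem \ref{thm1}(a) applies.
\end{proof}

The rest of this section is needed only for Theorem \ref{thm3}, and in it the
weights take the two values $a$ and $1$. Let $d_e\in[0,1]$ be the increase of
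$T$ when $t(e)$ is set equal to $1$. If $d_e>0$, then $e$ lies on every optimal
crossing. The \emph{base} of an edge is its left or lower endpoint. Put
\[
N_x=\sum_{e\text{ based on line }x}d_e .
\]
Clearly $\sum_xN_x\le Ln$. We shall need the same bound for the sum of the
squares. Theorem~\ref{thm1}(b) alone gives this only up to a factor $\log^2n$.
The next lemma removes that factor. It shows that the edges with $d_e>0$ are
sparse along any one line.

\begin{lem}\label{lem:local}
Let $J\subset\{0,\dots,H\}$ be an interval of at most $r$ heights, and let $A$
be the set of edges of $S$ based in $\{x\}\times J$. There is a random variable
$V(x,J)\in[0,2r]$, determined by the edges within distance $Cr$ of
$\{x\}\times J$, such that
\[
\sum_{e\in A}d_e\le V(x,J)\qquad\text{and}\qquad\E V(x,J)\le Cr^{11/12}.
\]
\end{lem}

\begin{proof}
For $u,v\in\{x\}\times J$, let $\tau(u,v)$ be the passage time from $u$ to $v$
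inside $S$. Let $d_e(u,v)$ be its increase when $t(e)$ is set equal to $1$. In
every configuration an optimal path for $\tau(u,v)$ has at most $Lr$ edges. So
$d_e(u,v)$ is determined by the edges within distance $Cr$ of $u$, and the
numbers $\pi_e=\E d_e(u,v)$ satisfy $\sum_e\pi_e\le Lr$.

The covariance of $\tau(u,v)$ with $1_{\{t(e)=1\}}$ is $(1-p)\pi_e$. Translating
both $u$ and $v$ by $(j,0)$ changes $\tau$ by at most $2j$, and it maps $S$ to
itself. Bessel's inequality, applied to the difference of the two passage times,
gives
\[
\sum_e(\pi_e-\pi_{e-(j,0)})^2\le Cj^2 .
\]
Since $|A|\le2r$, it follows that
\[
\sum_{e\in A}\pi_e\le\sum_{e\in A-(j,0)}\pi_e+Cj\sqrt r .
\]
The sets $A-(j,0)$ are disjoint. Averaging over $1\le j\le r^{1/4}$, we get
$\sum_{e\in A}\pi_e\le Cr^{3/4}$. Therefore the variable
\[
U=\sum_{u,v\in\{x\}\times J}\ \sum_{e\in A}d_e(u,v)
\]
has $\E U\le Cr^{11/4}$.

Now let $M=\sum_{e\in A}d_e$, and suppose that $M\ge3$. List the edges of $A$
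with $d_e>0$ in their order along $\gamma$. Call a listed edge \emph{central} if
the listed edges before it have total weight $d$ at least $M/3-1$, and so do the
listed edges after it. The central edges have total weight at least $M/3$.

Let $e$ be central. Each weight is at most $1$, and each vertex is the base of
at most two edges. So $\gamma$ has at least $(M/3-1)/2$ vertices
$u\in\{x\}\times J$ before $e$, and at least as many such vertices $v$ after
$e$. For each such pair, $d_e\le d_e(u,v)$. Indeed, after raising $t(e)$ we may
replace the part of $\gamma$ between $u$ and $v$ by a new optimal path between
them. Hence
\[
U\ge\frac M3\Bigl(\frac{M/3-1}2\Bigr)^2 .
\]
Thus $M\le C(1+U^{1/3})$ in all cases. Take
$V(x,J)=\min\{2r,\,C(1+U^{1/3})\}$ and use Jensen's inequality.
\end{proof}

\begin{cor}\label{cor2}
For two-valued weights, $\sum_{x=0}^{n-1}\E N_x^2\le Cn$.
\end{cor}

\begin{proof}
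Let $\ell\ge2$ be a power of $2$, and cut $\{0,\dots,H\}$ into consecutive
intervals $J$ of $r=\lceil\sqrt\ell\rceil$ heights, the last one possibly
shorter. For a vertex $(x,y)$, consider the sum of $V(x,J)$ over the intervals
that meet $[y-2\ell,y+2\ell]$. It has at most $C\sqrt\ell$ terms, each at most
$C\sqrt\ell$, and its mean is at most $C_1\ell^{23/24}$ for a constant $C_1$.
Call $(x,y)$ \emph{$\ell$-bad} if the sum exceeds $2C_1\ell^{23/24}$. The terms
split into a bounded number of families of independent variables. By Hoeffding's
inequality, a vertex is $\ell$-bad with probability at most
\[
q_\ell=C\exp(-c\ell^{5/12}).
\]
This event is determined by the edges within distance $C_2\ell$ of the vertex,
for a constant $C_2$.

We bound the number $b_\ell$ of $\ell$-bad vertices on $\gamma$. Among them we
can choose $b_\ell/(C\ell^2)$ or more at mutual distance greater than
$2C_2\ell$. As in Lemma \ref{lem:pieces}, there are at most
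$(H+1)(Cn/k)^{2k}$ lists of $k$ vertices that can occur in order on $\gamma$. A
list separated in this way is entirely bad with probability at most $q_\ell^k$.
Take $k=\lceil C'(n\sqrt{q_\ell}+\log n)\rceil$ with $C'$ large. Then
$(H+1)(Cn/k)^{2k}q_\ell^k\le n^{-10}$. For $\ell>\log^3n$, a union bound shows
that with probability at least $1-n^{-10}$ the rectangle has no $\ell$-bad
vertex at all. So, with probability at least $1-n^{-5}$, for all dyadic
$\ell\le Ln$,
\begin{equation}\label{bad}
b_\ell\le C\ell^2\bigl(n\sqrt{q_\ell}+\log n\bigr)1_{\{\ell\le\log^3n\}} .
\end{equation}

Assume \eqref{bad} and the conclusions of Theorem \ref{thm1}. Note that $N_x$ is
at most twice the number of vertices of $\gamma$ on line $x$. So the lines with
$|P_x|\le1$ contribute at most $Cn$ to $\sum N_x^2$. If $\ell\le|P_x|<2\ell$,
then $N_x\le4\ell$. Moreover $N_x\le2C_1\ell^{23/24}$, by Lemma \ref{lem:local},
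unless the first vertex of $\gamma$ on line $x$ is $\ell$-bad. By Theorem
\ref{thm1}(b),
\[
\sum_{x:\ \ell\le|P_x|<2\ell}N_x^2\le C\ell^{23/24}\rho(\ell)+16\ell^2b_\ell .
\]
Only $\ell\le C\sqrt n\log n$ can occur. Summing over these dyadic $\ell$ gives
at most
\[
Cn\sum_\ell\bigl(\ell^{-1/24}\log\ell+\ell^4\sqrt{q_\ell}\bigr)
+C(\sqrt n\log n)^{47/24}+C\log^{13}n\le Cn .
\]
On the remaining event, which has probability at most $2n^{-5}$, we use
$\sum N_x^2\le(Ln)^2$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s5}

We return to general $F$ satisfying \eqref{hyp}. The proof uses two lemmas. The
first is a conditional form of the martingale inequality of Newman and Piza
\cite{NP}, applied to boxes as in \cite{Zh}.

Fix $m\in\R$ and put $a'=a+c_1/2$. For a finite set $B$ of edges, let $\omega^B$
be the configuration in which $t(e)$ is replaced by $\min(t(e),a')$ for
$e\in B$. Define
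\[
\Piv(B)=\{T(\omega)\ge m>T(\omega^B)\}.
\]

\begin{lem}\label{lem:NP}
Let $B_1,\dots,B_K$ be disjoint sets of at most $b$ edges. For each $k$, let
$\mathcal F_k$ be generated by the weights of a set of edges disjoint from
$B_k\cup B_{k+1}\cup\dots\cup B_K$. Then
\[
\sum_k\E\bigl[\P(\Piv(B_k)\mid\mathcal F_k)^2\bigr]\le\P(t(e)\le a')^{-2b}.
\]
\end{lem}

\begin{proof}
Let $h=1_{\{T<m\}}$, which is decreasing in the weights. Put
$w_k=\P(\Piv(B_k)\mid\mathcal F_k)$ and $q=\P(t(e)\le a')^b>0$. Let $\chi_k$ be
the indicator that all weights in $B_k$ are at most $a'$. The law of $t(e)$
given $t(e)\le a'$ is stochastically smaller than the law of $\min(t(e),a')$.
Therefore
\[
\E[h\mid\mathcal F_k,\chi_k=1]-\E[h\mid\mathcal F_k]
\ge\E[h(\omega^{B_k})-h(\omega)\mid\mathcal F_k]=w_k .
\]
It follows that $\E[h(\chi_k-\E\chi_k)\mid\mathcal F_k]\ge qw_k$.

The terms of $Z=\sum_kw_k(\chi_k-\E\chi_k)$ are orthogonal, because for $k<l$
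the variable $\chi_l$ is independent of $(w_k,\chi_k,w_l)$. Hence
\[
q\sum_k\E w_k^2\le\E[hZ]\le(\E Z^2)^{1/2}\le\Bigl(\sum_k\E w_k^2\Bigr)^{1/2}.\qedhere
\]
\end{proof}

The second lemma does not refer to percolation. Suppose that a random index $y$
makes the sum of two independent quantities small, and that $y$ cannot be
predicted from either of them. The lemma says that many indices must then make
the sum small.

\begin{lem}\label{lem:reg}
For all $\theta,M>0$ there is $\delta>0$ with the following property. Let $\xi$
and $\eta$ be independent random elements, and let $G$ be an event determined by
$(\xi,\eta)$. Let $E_1,\dots,E_N\subset G$ be disjoint events determined by
$(\xi,\eta)$, with
\[
\sum_y\P(E_y)\ge\theta,\qquad
\sum_y\E\bigl[\P(E_y\mid\xi)^2\bigr]\le\frac MN,\qquad
\sum_y\E\bigl[\P(E_y\mid\eta)^2\bigr]\le\frac MN .
\]
Let $f_y(\xi)$ and $g_y(\eta)$ be measurable functions with values in
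$(-\infty,\infty]$, and let $m'\in\R$. If $f_y+g_y\le m'$ on $E_y$ for each $y$,
then
\[
\sum_y\P\bigl(G\cap\{f_y+g_y\le m'\}\bigr)\ge\delta N .
\]
\end{lem}

\begin{proof}
Choose $\eps>0$ with $5\eps+2\sqrt{\eps M}\le\theta/2$. We identify $G$ with a
subset of the product of the ranges of $\xi$ and $\eta$. Call a rectangle
$X\times Y$ in this product \emph{$\eps$-regular} if
\[
|\P(G\mid A\times B)-\P(G\mid X\times Y)|\le\eps
\]
whenever $A\subset X$ and $B\subset Y$ satisfy $\P(A)\ge\eps\P(X)$ and
$\P(B)\ge\eps\P(Y)$.

By Szemer\'edi's regularity lemma \cite{Sz}, the two ranges have partitions
$\{X_i\}$ and $\{Y_j\}$, each with at most $k=k(\eps)$ parts, such that the
rectangles $X_i\times Y_j$ that are not $\eps$-regular have total probability at
most $\eps$. The usual proof works on any probability spaces. If the conclusion
fails for a pair of partitions, refine them by sets that witness the
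irregularity. The mean square of the conditional expectation of $1_G$ then
increases by at least $\eps^5$, and this can happen at most $\eps^{-5}$ times.

Let $(\xi,\eta)\in E_y$, with $\xi\in X_i$ and $\eta\in Y_j$. Define
\[
A=\{\xi'\in X_i:f_y(\xi')\le f_y(\xi)\},\qquad
B=\{\eta'\in Y_j:g_y(\eta')\le g_y(\eta)\}.
\]
Call the outcome \emph{good} if:
\begin{itemize}
\item[(i)] $X_i\times Y_j$ is $\eps$-regular, $\P(G\mid X_i\times Y_j)\ge2\eps$,
and $\P(X_i),\P(Y_j)\ge\eps/k$;
\item[(ii)] $\P(A)\ge\eps\P(X_i)$ and $\P(B)\ge\eps\P(Y_j)$.
\end{itemize}
The outcomes in $G$ that violate (i) have probability at most
$\eps+2\eps+2\eps$.

For fixed $y$, let $\Gamma_y$ be the set of $\xi$ with $\P(A)<\eps\P(X_i)$.
Within each part, these are the points where the conditional distribution
function of $f_y$, evaluated at $f_y(\xi)$, is less than $\eps$. So
$\P(\Gamma_y)\le\eps$. By the Cauchy--Schwarz inequality,
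\[
\sum_y\P(E_y\cap\{\xi\in\Gamma_y\})
\le\Bigl(\sum_y\E\bigl[\P(E_y\mid\xi)^2\bigr]\Bigr)^{1/2}(\eps N)^{1/2}\le\sqrt{\eps M}.
\]
The same bound holds for $\eta$. So the good outcomes have probability at least
$\theta/2$. Since $\sum_y\P(E_y)^2\le M/N$, at least $\theta^2N/(4M)$ of the
events $E_y$ contain a good outcome.

For such a $y$, take the sets $A$ and $B$ of one good outcome in $E_y$. On
$A\times B$ we have $f_y+g_y\le m'$. By (i) and (ii),
\[
\P\bigl(G\cap(A\times B)\bigr)\ge\eps\,\P(A)\P(B)\ge\eps^5/k^2 .
\]
The lemma follows with $\delta=\theta^2\eps^5/(4Mk^2)$.
\end{proof}

We now prove Theorem \ref{thm2}. Fix $\theta>0$, and suppose that the event
$G=\{m\le T\le m+1\}$ has probability at least $2\theta$. We show that $n$ is
bounded by a constant depending only on $F$, $\kappa$ and $\theta$.

\medskip\noindent\emph{Choice of a line.}
By Corollary \ref{cor1}, we can choose $r$, and then $\ell$, so that
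\begin{equation}\label{ell}
c_1\ell/2>r+2
\end{equation}
and, for large $n$, the expected number of lines that are not regular is at most
$\theta(n-1)/2$. Then at least half of the lines $1,\dots,n-1$ are regular with
probability at least $1-\theta$.

Put $R=r+\ell+1$. Let $B^-_{x,y}$ and $B^+_{x,y}$ be the sets of edges of $S$
with both endpoints in
\[
[x-R,x]\times[y-R,y+R]\qquad\text{and}\qquad[x+1,x+R]\times[y-R,y+R],
\]
respectively. An edge of $S$ is a \emph{left edge} for $x$ if both its endpoints
have first coordinate at most $x$. Otherwise it is a \emph{right edge}. Let
$\xi_x$ and $\eta_x$ be the weights of the left and right edges. Define
\[
\Sigma_x=\sum_{y=0}^H\Bigl(\E\bigl[\P(\Piv(B^+_{x,y})\mid\xi_x)^2\bigr]
+\E\bigl[\P(\Piv(B^-_{x,y})\mid\eta_x)^2\bigr]\Bigr).
\]
Group the pairs $(x,y)$ by the residues of $x$ modulo $R+1$ and of $y$ modulo
$2R+1$. Within one group the boxes $B^+_{x,y}$ are disjoint, and Lemma
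\ref{lem:NP} applies when they are ordered by increasing $x$. It applies to the
boxes $B^-_{x,y}$ when they are ordered by decreasing $x$. Hence
$\sum_{x=1}^{n-1}\Sigma_x\le C_R$, with $C_R$ depending only on $F$, $\kappa$
and $R$. At most $n/4$ lines have $\Sigma_x>4C_R/n$. So we can fix $x$ such that
\begin{equation}\label{line}
\P(G\cap\{\text{line $x$ is regular}\})\ge\theta
\qquad\text{and}\qquad\Sigma_x\le M/N,
\end{equation}
where $N=H+1$ and $M=8\kappa C_R$.

\medskip\noindent\emph{The events $E_y$.}
Let $E_y$ be the event that $G$ occurs, line $x$ is regular, and $\gamma$ first
meets line $x$ at height $y$. These events are disjoint, and their probabilities
sum to at least $\theta$.

On $E_y$, the subpath $P$ in (R2) lies in $B^-_{x,y}$. Its ends can be joined
inside that box by a monotone path. After the weights in the box are lowered,
this path takes time at most
\[
a'|\Delta(P)|\le a|\Delta(P)|+c_1\ell/2\le T(P)-c_1\ell/2 .
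\]
So lowering the weights in $B^-_{x,y}$ saves at least $c_1\ell/2$, which exceeds
$1$. By (R1), the subpath in (R3) lies in $B^+_{x,y}$, and the same argument
applies to it. Since $m\le T\le m+1$ on $G$,
\[
E_y\subset\Piv(B^-_{x,y})\cap\Piv(B^+_{x,y}).
\]
By \eqref{line}, the events $E_y$ satisfy the three numerical hypotheses of
Lemma \ref{lem:reg}, with $\xi=\xi_x$ and $\eta=\eta_x$.

\medskip\noindent\emph{The functions $f_y$ and $g_y$.}
Let $\tilde f_y$ be the least time from line $0$ to $(x,y)$ along left edges.
Set $f_y=\tilde f_y$ if lowering the weights in $B^-_{x,y}$ reduces $\tilde f_y$
by at least $c_1\ell/2$. Otherwise set $f_y=\infty$. Let $g_y$ be the least time
from $(x,y)$ to line $n$ along right edges. Then $f_y$ is a function of $\xi_x$,
and $g_y$ is a function of $\eta_x$.

On $E_y$, the part of $\gamma$ before $(x,y)$ attains $\tilde f_y$. By the saving
found above, $f_y=\tilde f_y$. To bound $g_y$, step from $(x,y)$ to $(x+1,y)$.
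Then move along line $x+1$ to the vertex at which $\gamma$ arrives after its last
visit to line $x$, and follow $\gamma$ from there. By (R1), this adds at most
$r+1$ edges. Thus, on $E_y$,
\[
f_y+g_y\le T+r+1\le m':=m+r+2 .
\]

\medskip\noindent\emph{Conclusion.}
On $G\cap\{f_y+g_y\le m'\}$ we have $T\ge m$. On the same event, by \eqref{ell},
\[
T(\omega^{B^-_{x,y}})\le f_y-c_1\ell/2+g_y<m .
\]
So this event is contained in $\Piv(B^-_{x,y})$. Lemma \ref{lem:reg}, the
Cauchy--Schwarz inequality and \eqref{line} now give
\[
\delta N\le\sum_{y=0}^H\P(\Piv(B^-_{x,y}))\le(N\Sigma_x)^{1/2}\le\sqrt M .
\]
Neither $\delta$ nor $M$ depends on $n$, $H$ or $m$, and $N\ge n/\kappa$.
Therefore $n$ is bounded. Hence $Q_n\le2\theta$ for all large $n$, and
$Q_n\to0$. The last two assertions of the theorem follow by covering a bounded
interval with unit intervals. \qed

\section{Proof of Theorem \ref{thm3}}\label{s6}

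The weights are now two-valued. Increasing $\kappa$ if necessary, we may assume
that $1/\kappa\le\lambda$. For a function $f$ of finitely many weights, the
\emph{influence} of $e$ is
\[
I_e(f)=\E\bigl|f(\omega\text{ with }t(e)=a)-f(\omega\text{ with }t(e)=1)\bigr| .
\]
We use the theorem of Benjamini, Kalai and Schramm \cite{BKS1}, in the form for
biased measures and $[0,1]$-valued functions given in \cite{ABGM}; see also
\cite{KK}.

\begin{lem}\label{lem:BKS}
Fix $p\in(0,1)$. Let each $f_n$ be a function of finitely many weights, with
values in $[0,1]$. If $\sum_eI_e(f_n)^2\to0$, then $(f_n)$ is noise sensitive.
\end{lem}

We shall spread the influences by averaging over vertical translates of the
rectangle. Write $H=H_n$ and $m=m_n$. Let $T_z$ be the crossing time in the
strip $\Z\times\{z,\dots,z+H\}$, and let $h_z=1_{\{T_z\le m\}}$. Thus $T_0=T$.

\begin{lem}\label{lem:shift}
For large $n$, all $m$ and all integers $z\ge0$,
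\[
\P(h_z\ne h_0)\le\frac{4z}{\lambda n}+2n^{-5}.
\]
\end{lem}

\begin{proof}
Put $W=\lfloor(s+\lambda/2)n\rfloor$. The function $\mu(v)-\mu_1v_1$ vanishes
only if $|v_2|\le sv_1$. It therefore has a positive minimum on the compact set
$\{|v_1|\le1,\ s+\lambda/2\le|v_2|\le\kappa\}$. Apply Theorem \ref{thm1}(c) to the
subpath between a lowest and a highest vertex of $\gamma$. For large $n$, it
shows that with probability at least $1-n^{-5}$ their heights differ by at most
$W$.

Let $A_j$ be the event that some path in $\Z^2$ from $\{0\}\times\Z$ to
$\{n\}\times\Z$ has time at most $m$, lowest height $j$, and highest height at
most $j+W$. Put $g=H-W\ge\lambda n/2$ and
\[
A_j^*=A_j\setminus(A_{j+1}\cup\dots\cup A_{j+g}).
\]
The events $A_0^*,\dots,A_g^*$ are disjoint, and all the $A_j^*$ have the same
probability. So $\P(A_j^*)\le2/(\lambda n)$.

Suppose that $h_0=1$, that $h_z=0$, and that the heights on $\gamma$ differ by at
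most $W$. Since $h_z=0$, the path $\gamma$ goes below height $z$. So $A_j$ occurs
for some $0\le j<z$. Also because $h_z=0$, none of $A_z,\dots,A_{z+g}$ occurs.
Thus $A_j^*$ occurs for the largest such $j$, and
\[
\P(h_0=1,\,h_z=0)\le\frac{2z}{\lambda n}+n^{-5}.
\]
The event $\{h_0=0,\,h_z=1\}$ has the same probability, because $h_0$ and $h_z$
have the same law.
\end{proof}

Let $\varphi$ equal $1$ on $(-\infty,m]$, equal $0$ on $[m+1,\infty)$, and be
linear in between. Fix $\delta\in(0,1)$, put $K=\lceil\delta n\rceil$, and
define
\[
f_n=\frac1K\sum_{z=0}^{K-1}\varphi(T_z).
\]
We have $\E(\varphi(T_z)-h_z)^2\le Q_n$. Together with Lemma \ref{lem:shift},
this gives
\begin{equation}\label{close}
\|f_n-h_0\|_2\le Q_n^{1/2}+\bigl(4\delta/\lambda+2n^{-5}\bigr)^{1/2}.
\end{equation}

We next bound the influences. Conditioning on $t(e)=a$, and using that $\varphi$
is $1$-Lipschitz and $d_e\le1$, we obtain
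\[
I_e(\varphi(T))\le p^{-1}\,\E\bigl[d_e\,1_{\{|T-m|\le1\}}\bigr].
\]
Let $\mathcal I_x$ be the sum of these influences over the edges based on line
$x$. By the Cauchy--Schwarz inequality,
\[
\mathcal I_x^2\le p^{-2}\bigl(\E[N_x1_{\{|T-m|\le1\}}]\bigr)^2\le2p^{-2}Q_n\,\E N_x^2 .
\]
If the base of $e$ has first coordinate $x$, then by translation invariance
\[
I_e(f_n)\le\frac1K\sum_{z=0}^{K-1}I_{e-(0,z)}(\varphi(T))\le\frac{\mathcal I_x}K .
\]
The function $f_n$ depends on at most $2(H+K)$ such edges for each
$0\le x\le n-1$, and on no other edges. By Corollary \ref{cor2} and Theorem
\ref{thm2},
\[
\sum_eI_e(f_n)^2\le\frac{2(H+K)}{K^2}\sum_{x=0}^{n-1}\mathcal I_x^2
\le C\delta^{-2}Q_n\longrightarrow0 .
\]
By Lemma \ref{lem:BKS}, the sequence $(f_n)$ is noise sensitive.

Finally, since $h_0$ and $f_n$ take values in $[0,1]$,
\[
\bigl|\Cov(h_0(\omega),h_0(\omega^\eps))-\Cov(f_n(\omega),f_n(\omega^\eps))\bigr|
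\le2\|f_n-h_0\|_2 .
\]
By \eqref{close},
\[
\limsup_{n\to\infty}\bigl|\Cov(h_0(\omega),h_0(\omega^\eps))\bigr|\le4\sqrt{\delta/\lambda}.
\]
Letting $\delta\to0$ proves Theorem \ref{thm3}. \qed

\section*{Acknowledgments}

Several ideas here are borrowed. Counting the defects of an optimal path by
means of Marchand's inequality, and repairing them one box at a time inside the
Newman--Piza inequality, is due to Zhang \cite{Zh}. The union bound over cut
points in Lemma \ref{lem:pieces} is in the tradition of \cite{Al}. The
comparison of influences with their translates in Lemma \ref{lem:local} follows
an idea of Dembin, Elboim and Peled \cite{DEP}. Averaging over translates comes
from \cite{BKS2}. The plan of deducing noise sensitivity from a small ball
estimate and vertical symmetry is that of Ahlberg and de la Riva \cite{AR}. The
proof of Lemma \ref{lem:reg} is modeled on that of the Ruzsa--Szemer\'edi
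theorem \cite{RS}.

\end{document}
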